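# The Marvizi–Melrose series of an analytic convex domain.

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider plane domains with analytic boundary of positive curvature. We show that the Marvizi–Melrose series is Borel summable, and that its sum determines Mather's β-function at the Diophantine rotation numbers near 0. The actions of the KAM curves near the boundary are therefore determined by the Dirichlet spectrum. As a second application, we show that the series can converge only if the billiard is integrable near the boundary.

**Résumé.** Pour un domaine plan à bord analytique de courbure strictement positive, nous montrons que la série de Marvizi–Melrose est sommable au sens de Borel, et que sa somme détermine la fonction β de Mather aux nombres de rotation diophantiens proches de 0. Les actions des courbes KAM près du bord sont donc déterminées par le spectre de Dirichlet. Nous montrons aussi que la série ne converge que si le billard est intégrable près du bord.

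*Key words:* billiard, Borel summation, complex invariant curve, isospectral. *MSC2020:* 37C83, 37J40, 40G10, 58J53.

## 0. Introduction.

Melin and Sjöstrand [MeSj] found that, with two degrees of freedom, invariant tori whose frequency ratio is not real can be constructed without small divisors. In [Sj] the construction was carried down to a closed orbit at which the tori degenerate. One puts the system in normal form to high order and builds the complex tori in each shell around the orbit. The pieces then fit together into one function whose Taylor series is the normal form. The purpose there was to locate resonances. Here we apply this scheme to the boundary of a convex billiard table, with inverse spectral questions in view.

By a *domain* we mean a bounded convex plane domain whose boundary is analytic and has positive curvature. Let $\ell$ be its perimeter and $L_q$ the largest perimeter of an inscribed convex $q$-gon. Marvizi and Melrose [MaMe] showed that
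$$L_q\sim \ell-\sum_{j\ge3,\ j\ {\rm odd}}\beta_j\,q^{1-j},\qquad q\to\infty, \tag{0.1}$$
and that the Dirichlet spectrum determines $\ell$ and the $\beta_j$. We call $\widehat B=\sum\beta_j\omega^j$ the Marvizi–Melrose series. It is the Taylor series at $0$ of $B(\omega)=\beta(\omega)+\ell\omega$, where $\beta$ is Mather's function. The $\beta_j$ are integrals of local expressions in the curvature, and in the $C^\infty$ class they do not determine the table ([BuKa], [Vi]).

The values of $\beta$ at Diophantine numbers give the lengths and Lazutkin parameters of the caustics of [La] (see [Si, Chapter 3]), and one would like to know whether these are spectral invariants too. They are known to be constant along continuous isospectral deformations, under suitable hypotheses: see Popov [Po] and Siburg [Si] for the length spectrum, and Popov–Topalov [PoTo] for the Laplace spectrum. To our knowledge the question has remained open for two isospectral domains that are not joined by such a deformation. The closest result is due to Fierobe, Kaloshin and Trujillo [FiKaTr], following [CaMaSa] and [CMSS]. They show that if the β-functions of two analytic billiards agree on a subset of positive measure of a Diophantine set near 0, then they agree on all of that set, and the Marvizi–Melrose invariants agree.

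We prove that the Taylor series alone suffices. It is Borel summable in the imaginary direction, and its sum is the action of the invariant curves with complex rotation number (Theorem 2.2). For $\tau\ge3$ let
$$\mathcal D_\tau=\{\omega\in\,]0,1[\,;\ |\omega-p/q|\ge e^{-1/\sqrt\omega}\,q^{-\tau}\ \text{ for all }p\in\mathbf Z,\ q\ge1\}. \tag{0.2}$$
The complement of $\mathcal D_\tau$ in $]0,r[$ has measure $O(e^{-1/\sqrt r})$. We recover $B$ on $\mathcal D_\tau$, near $0$, as the boundary value of the Borel sum. Thus *any two isospectral domains have the same β-function on $\mathcal D_\tau$ near $0$*, with no symmetry, genericity or closeness assumption. See Theorem 4.1.

In section 4 we also show that *if $\widehat B$ converges, then a neighborhood of the boundary is foliated by invariant curves* (Theorem 4.2). By the near-boundary Birkhoff theorem of the recent preprints [OA1], [OA2], it follows that the series diverges for every domain except ellipses, and that each ellipse is determined among analytic domains by its Marvizi–Melrose invariants. Only this consequence, Corollary 4.3, depends on those preprints. For an earlier attempt to characterize ellipses by such invariants, see [Am] and the discussion in [HeZe].

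Section 1 is a form of Neishtadt's averaging [Ne]; for billiards, compare [GrPo] and [MaRaTa]. The factorization of the linearized equation is that of Levi and Moser [LeMo]. The idea of estimating a resonant term by a residue comes from Krikorian [Kr], who used it to show that a convergent Birkhoff normal form forces an abundance of invariant curves.

## 1. Normal forms.

Let $s$ be arclength, $\gamma(s)$ the corresponding boundary point and $\kappa$ the curvature. We use Lazutkin's parameter $x=\Lambda^{-1}\int_0^s\kappa^{2/3}ds$, where $\Lambda=\int_0^\ell\kappa^{2/3}ds$. For $x\le y\le x+1$ put
$$h(x,y)=s(y)-s(x)-|\gamma(s(y))-\gamma(s(x))|. \tag{1.1}$$
Subscripts on $h$ denote partial derivatives. If $x<y<x+1$ and the chord from $x$ to $y$ meets the boundary at the angles $\varphi,\varphi_1$, then
$$-h_1=s'(x)(1-\cos\varphi),\qquad h_2=s'(y)(1-\cos\varphi_1),\qquad h_{12}<0. \tag{1.2}$$
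For a reduced fraction $p/q\in\,]0,1/2]$ we have
$$B(p/q)=\min\Big\{\frac1q\sum_{j=0}^{q-1}h(x_j,x_{j+1});\ 0\le x_{j+1}-x_j\le1,\ x_q=x_0+p\Big\}. \tag{1.3}$$
In particular $L_q=\ell-qB(1/q)$. The function $B$ extends to a continuous convex function on $[0,1/2]$, differentiable at every irrational point ([Si, Theorem 1.3.7]).

Near the diagonal, the chord length is $y-x$ times a positive symmetric analytic function. So $h$ extends analytically, with $h(y,x)=-h(x,y)$. Its leading term is $\kappa^2(s(y)-s(x))^3/24$, and antisymmetry gives $h=\Lambda^3(y-x)^3/24+O((y-x)^5)$. A dilation multiplies $h$, $B$ and $\Lambda^3$ by the same factor, so in sections 1–3 we may assume $\Lambda^3=4$. Then
$$h(x,x+v)=G(x,v)=\tfrac16v^3+v^5H(x,v), \tag{1.4}$$
where $H$ is 1-periodic in $x$ and holomorphic near $\{|{\rm Im}\,x|\le4\sigma,\ |v|\le4\sigma\}$ for some $\sigma>0$. Constants $C,c>0$ depend only on the domain.

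For a 1-periodic function $f(\theta)$, write $[f]$ for its mean, and put
$$\|f\|_\rho=\sum_k|\widehat f(k)|e^{2\pi|k|\rho}.$$
This is an algebra norm. Let $\Pi_N$ be the projection on the modes $0<|k|\le N$.

If $F$ is $H$ or one of its derivatives, the Taylor coefficients of $F(\theta+u,v)$ at $u=v=0$ satisfy $\|F_{jk}\|_\sigma\le C(2\sigma)^{-j-k}$. Hence $(u,v)\mapsto F(\theta+u,v)$ is holomorphic for the norm $\|\cdot\|_\rho$ on the ball $\|u\|_\rho,\|v\|_\rho<\sigma$. Its derivatives there are bounded uniformly for $0\le\rho\le\sigma$. This justifies all Taylor expansions below.

Given $\omega\in\mathbf C$, put
$$f^\pm(\theta)=f(\theta\pm\omega),\qquad \nabla f=f^+-f,\qquad \nabla^*f=f^--f.$$
Then $[f\nabla w]=[w\nabla^*f]$. Inverses of $\nabla$ and $\nabla^*$ are taken on functions of mean zero. For $U(\theta)=\theta+u(\theta)$ with $u$ periodic, we define
$$A(U)=[h(U,U^+)],\quad E(U)=h_1(U,U^+)+h_2(U^-,U),\quad I(U)=[U'h_2(U^-,U)]. \tag{1.5}$$
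The differential of $A$ is $v\mapsto[E(U)v]$. Since $A$ is invariant under translations of $\theta$,
$$[U'E(U)]=0. \tag{1.6}$$
A real increasing solution of $E(U)=0$ parametrizes an invariant curve on which the billiard map is the rotation $\theta\mapsto\theta+\omega$.

**Lemma 1.1.** *Let $0<\omega<1/2$, and let $U$ be real and $C^1$ with $U'>0$. Then $B(\omega)\le A(U)$, and*
$$B(\nu)\ge A(U)+(\nu-\omega)I(U)-\sup|E(U)|,\qquad 0\le\nu\le1/2.$$

**Proof.** For rational $\nu$, insert $x_j=U(\theta+j\nu)$ in (1.3) and average over $\theta$. Letting $\nu\to\omega$ gives the first inequality.

Define $\chi$ by $\chi(U(\theta))=U(\theta+\omega)$, and $S$ by $S'(y)=h_2(\chi^{-1}(y),y)$. Then $S(y+1)-S(y)=I(U)$. Since $h_{12}<0$, the $y$-derivative of $h(x,y)+S(x)-S(y)$ has the sign of $y-\chi(x)$. So this function is bounded below by its value $W(x)$ at $y=\chi(x)$.

The function $W$ is periodic, $W'(U)=E(U)$ and $[W(U)]=A(U)-\omega I(U)$. Hence $W\ge A(U)-\omega I(U)-\sup|E(U)|$. Summing along a configuration in (1.3) gives the second inequality for rational $\nu$, and it extends by continuity. ∎

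We next solve $\Pi_NE(U)=0$ for $N\ge N_0\gg1$ and $|\omega|\le1/(2N)$. The operators
$$T=\omega\nabla^{-1}\Pi_N,\qquad T^*=\omega(\nabla^*)^{-1}\Pi_N$$
have the multipliers $\omega/(e^{\pm2\pi ik\omega}-1)$. These are holomorphic in $\omega$ and $O(1/|k|)$, because $|2\pi k\omega|\le\pi$.

Take $u=Tz$ with $z=\Pi_Nz$, so that $\nabla U=\omega(1+z)$. By (1.4),
$$E(U)=G_x(U,\nabla U)+\nabla^*G_v(U,\nabla U)=\omega^5F_1+\omega^2\nabla^*\big(z+\tfrac12z^2+\omega^2F_2\big),$$
where $F_1=(1+z)^5H_x$ and $F_2=(1+z)^4(5H+vH_v)$ are evaluated at $(x,v)=(\theta+Tz,\omega(1+z))$. It is therefore enough to solve
$$z=\Phi_N(z):=-\Pi_N\big(\tfrac12z^2+\omega^2F_2\big)-\omega^2T^*F_1. \tag{1.7}$$
For $0\le\rho\le\sigma$, the map $\Phi_N$ is a $\frac12$-contraction of a small fixed ball for $\|\cdot\|_\rho$. Its fixed point $z_N$ is holomorphic in $\omega$, is real for real $\omega$, and satisfies $\|z_N\|_\sigma\le C|\omega|^2$.

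Let $U_N=\theta+u_N$, with $u_N=Tz_N$. Then $\|E(U_N)\|_{\sigma-|\omega|}\le C$ and $\Pi_NE(U_N)=0$. By (1.6), also $[E(U_N)]=-[u_N'E(U_N)]=0$. Only the modes $|k|>N$ remain, so
$$\|u_N'\|_\sigma\le C|\omega|^2,\qquad \|E(U_N)\|_{\sigma/2}\le Ce^{-cN}. \tag{1.8}$$

Put $A_N(\omega)=A(U_N)=\omega^3/6+O(\omega^5)$. The maps $\Phi_N$ and $\Phi_{N+1}$ differ only through their projections. Thus $\|\Phi_N(z_{N+1})-z_{N+1}\|_{\sigma/2}\le Ce^{-cN}$, and the contraction property gives
$$\|U_{N+1}-U_N\|_{\sigma/2}+|A_{N+1}-A_N|\le Ce^{-cN},\qquad|\omega|\le1/(2N+2). \tag{1.9}$$

Let $d_{N_0}=A_{N_0}$, and $d_N=A_N-A_{N-1}$ for $N>N_0$. The $j$th Taylor coefficient of $d_N$ is $O(e^{-cN}(2N)^j)$. Denote the sum of these coefficients over $N$ by $\beta_j$; we check below that this agrees with (0.1).

Let $N(\omega)$ be the integer part of $1/(4|\omega|)$. If $N\le N(\omega)$, the Taylor remainder of order $n$ of $d_N$ at $\omega$ is $O(e^{-cN}(2N|\omega|)^n)$. If $N>N(\omega)$, then $4N|\omega|>1$, and the Taylor polynomial of degree $n-1$ is $O(e^{-cN}(4N|\omega|)^n)$. Since $\sum_Ne^{-cN}(4N)^n\le C^{n+1}n!$, we get
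$$\Big|A_{N(\omega)}(\omega)-\sum_{j<n}\beta_j\omega^j\Big|\le C^{n+1}n!\,|\omega|^n,\qquad n\ge0. \tag{1.10}$$
For small real $\omega>0$, Lemma 1.1 and (1.8) give $|B(\omega)-A_{N(\omega)}(\omega)|\le Ce^{-c/\omega}$. So the $\beta_j$ are the coefficients in (0.1). We have proved:

**Proposition 1.2.** *For $N\ge N_0$ there are functions $U_N=\theta+u_N$ with $[u_N]=0$, holomorphic for $|\omega|\le1/(2N)$ and real for real $\omega$, which satisfy (1.8) and (1.9). Their actions satisfy (1.10), where $\sum\beta_j\omega^j$ is the Marvizi–Melrose series.*

## 2. Complex invariant curves.

Fix $\delta,\omega_1>0$ small. For $0<\rho\le\sigma/2$, we call $U=\theta+u$ *$\rho$-admissible* if $[u]=0$ and $\|u'\|_\rho\le\delta$. Let $U$ be $\rho$-admissible, and assume
$$0<|\omega|\le\omega_1,\qquad \eta:=|{\rm Im}\,\omega|\le\rho/8.$$
All constants in this section are independent of $\rho$. Notice that
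$$\|w^\pm\|_r\le\|w\|_{r+\eta}\le\|w^+\|_r+\|w^-\|_r.$$

Put
$$g=U'E(U),\qquad a=-h_{12}(U,U^+)\,U'\,(U')^+,\qquad \mathcal Lw=\nabla^*(a\nabla w). \tag{2.1}$$
We have $h_{12}(x,x+v)=-v+O(v^3)$ and $\nabla U=\omega\int_0^1U'(\theta+\lambda\omega)\,d\lambda$. Hence $a/\omega-1$ and $a^-/\omega-1$ have norm $\le1/4$ for $\|\cdot\|_{3\rho/4}$.

Comparing the linearization of $E$ with the $\theta$-derivative of $E(U)$, we find
$$U'E(U+U'w)=g+\mathcal Lw+U'E(U)'w+Q(w). \tag{2.2}$$
For $0\le r\le3\rho/4$ and $\|w\|_{r+\eta}\le\delta$, the remainder satisfies
$$\|Q(w)\|_r\le C\|w\|_{r+\eta}^2,\qquad\|dQ(w)v\|_r\le C\|w\|_{r+\eta}\|v\|_{r+\eta}. \tag{2.3}$$
We shall also use the weighted mean and variance
$$\mu(\psi)=[\psi/a]\big/[1/a],\qquad V(\psi)=[(\psi-\mu(\psi))^2/a].$$

Now let $\eta>0$ and $r=\rho/2$. As in [MeSj], there are no small divisors, since $|e^{2\pi ik\omega}-1|\ge\eta$ for all $k\ne0$. If $[f]=0$, the equation $\mathcal Lw=f$ has a unique solution $w=\mathcal L^{-1}f$ with $[U'w]=0$. It is given by
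$$\psi=(\nabla^*)^{-1}f,\qquad \nabla w=(\psi-\mu(\psi))/a.$$
Since $|\omega|\ge\eta$, we have $\|w\|_r\le C\eta^{-3}\|f\|_r$. The same bound holds for $w^+=w+\nabla w$ and for $w^-=w-(\psi+f-\mu(\psi))/a^-$. So there is no loss in the width of the strip:
$$\|\mathcal L^{-1}f\|_{r+\eta}\le C\eta^{-3}\|f\|_r,\qquad [f\mathcal L^{-1}f]=[\psi\nabla w]=V(\psi). \tag{2.4}$$

Assume that $\|E(U)\|_{3\rho/4}\le\epsilon\le\eta^8$. Then $\|E(U)'\|_r\le C\epsilon/\eta$. Writing $f^\circ=f-[f]$, consider the equation
$$w=-\mathcal L^{-1}\big(g+U'E(U)'w+Q(w)\big)^\circ. \tag{2.5}$$
On the ball $\|w\|_{r+\eta}\le2\eta^4$, the right hand side has norm $\le C\eta^5$ and Lipschitz constant $\le C\eta$. Since $\eta\le\omega_1$ is small, there is a unique solution in this ball, and $\|w\|_{r+\eta}\le C\eta^{-3}\epsilon$.

Put $\widetilde U=U+U'w$. By (2.2), $U'E(\widetilde U)$ is a constant. By (1.6), its product with $[\widetilde U'/U']=1+O(\eta^3)$ vanishes. Hence $E(\widetilde U)=0$. Conversely, every exact solution with $[\widetilde U-U]=0$ gives a solution of (2.5).

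Taylor's formula and (2.2) give
$$A(\widetilde U)=A(U)+[gw]+\tfrac12[w(\mathcal Lw+U'E(U)'w)]+O(\|w\|_{r+\eta}^3).$$
By (2.5), $\mathcal Lw=-g+O(\eta^{-6}\epsilon^2)$ and $w=-\mathcal L^{-1}g+O(\eta^{-9}\epsilon^2)$. Together with (2.4), this yields:

**Proposition 2.1.** *Let $U$ be $\rho$-admissible, $|\omega|\le\omega_1$, $0<\eta\le\rho/8$ and $\|E(U)\|_{3\rho/4}\le\epsilon\le\eta^8$. There is a unique solution of $E(\widetilde U)=0$ with $[\widetilde U-U]=0$ and $\|\widetilde U-U\|_{\rho/2+\eta}\le\eta^4$. It satisfies*
$$\|\widetilde U-U\|_{\rho/2+\eta}\le C\eta^{-3}\epsilon, \tag{2.6}$$
$$A(\widetilde U)=A(U)-\tfrac12V((\nabla^*)^{-1}g)+O(\eta^{-9}\epsilon^3). \tag{2.7}$$

If $U$ depends holomorphically on $\omega$, so do the iterates of (2.5), and hence so does $\widetilde U$. Since $\widetilde U$ is a critical point of $A$, we then have
$$\frac{d}{d\omega}A(\widetilde U)=I(\widetilde U). \tag{2.8}$$

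Choose $c_1>0$ small, decrease $\omega_1$, and consider the connected open set
$$\mathcal R=\{0<|\omega|<\omega_1,\ {\rm Im}\,\omega>e^{-c_1/|\omega|}\}.$$
For $\omega\in\mathcal R$, Proposition 2.1 applies with $\rho=\sigma/2$ to every $U_N$ with $1/8\le N|\omega|\le1/2$. By (1.9) and uniqueness, $\widetilde U$ does not depend on $N$. We thus get a single holomorphic function $B_+(\omega)=A(\widetilde U)$ on $\mathcal R$.

By (2.6), $|B_+-A_{N(\omega)}|\le Ce^{-c/|\omega|}$. Then (1.10) gives
$$\Big|B_+(\omega)-\sum_{j<n}\beta_j\omega^j\Big|\le C^{n+1}n!\,|\omega|^n,\qquad\omega\in\mathcal R,\ n\ge0. \tag{2.9}$$

The set $\mathcal R$ contains the disc $D_+=\{{\rm Im}\,\omega>|\omega|^2/\omega_1\}$, which is tangent to the real axis at $0$. Suppose two holomorphic functions on $D_+$ satisfy (2.9) with the same coefficients. Optimizing in $n$, their difference is $O(e^{-c/|\omega|})$. In the variable $1/\omega$, it is holomorphic and exponentially decaying in a whole half-plane, so it vanishes.

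Moreover, (2.9) on such a disc is exactly the hypothesis of the Nevanlinna–Sokal theorem [So], whose conclusion is the integral formula below.

**Theorem 2.2.** *For every domain, $\widehat B$ is Borel summable in the direction $i\mathbf R_+$. The series $\mathcal B(\xi)=\sum\beta_j\xi^j/j!$ converges near $0$ and continues along $i\mathbf R_+$ with at most exponential growth, and*
$$B_+(\omega)=\frac1\omega\int_0^{i\infty}e^{-\xi/\omega}\mathcal B(\xi)\,d\xi,\qquad\omega\in D_+.$$
*The function $B_+$ is the only holomorphic function on $D_+$ satisfying estimates of the form (2.9). In particular, if $\widehat B$ converges, then $B_+$ equals its sum near $0$ in $\mathcal R$.*

## 3. Real rotation numbers.

We now follow $B_+$ down to a small real number $\omega_*>0$, by repeating the passage from approximate to exact curves on smaller and smaller discs.

Fix $\tau\ge3$, and let $M\ge40\tau$ be a constant chosen below. For $0<t\le\omega_*$ put
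$$\epsilon=t^M,\qquad t'=t^{6/5},\qquad K=t^{-11/10},\qquad\Pi=\Pi_K,$$
$$\Delta(t)=\{|\omega-\omega_*|<t^\tau\},\qquad\Sigma(t)=\{\omega\in\Delta(t);\ {\rm Im}\,\omega>t^{2\tau}\}.$$
A *$t$-approximation* is a family of $t$-admissible functions $U$, holomorphic in $\omega\in\Delta(t)$ and real for real $\omega$, such that $\|E(U)\|_{3t/4}\le\epsilon$. For such a family, Proposition 2.1 with $\rho=t$ gives an exact solution $\widetilde U$ on $\Sigma(t)$.

We write $X\preceq Y$ if $|X|\le t^{-m}Y$ for all $t$ below a threshold depending only on $M$, $\tau$ and the domain. Here **the exponent $m$ depends only on $\tau$, and not on $M$**. Finitely many exponents $m$ occur, and we take $M\ge5m$ for each of them.

For example, $\|1/a\|_{3t/4}\preceq1$, since $|\omega|\ge t/2$. Cauchy estimates in $\theta$ or $\omega$ also cost only factors $\preceq1$. Since $Kt=t^{-1/10}$ and $Kt'\le1$, we have
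$$\|(1-\Pi)f\|_{t/4}\le\epsilon^3\|f\|_{t/2}\quad\text{if }[f]=0,\qquad\qquad\|\Pi f\|_{2t'}\preceq\|f\|_{L^2}. \tag{3.1}$$

Let $U$ be a $t$-approximation. We say that $t$ is *resonant* if some reduced fraction $\omega_0=p/q$, with $q\le K$, satisfies $|\omega_0-\omega_*|<2(t')^\tau$.

If $t$ is not resonant, the divisors $e^{2\pi ik\omega}-1$, $0<|k|\le K$, have modulus $\ge c(t')^\tau$ on $\Delta(t')$.

If $t$ is resonant, we work in the disc $\Delta_0=\{|\omega-\omega_0|\le t^\tau/2\}$, which lies in $\Delta(t)$ and contains $\Delta(t')$. Since $Kt^\tau\ll1/K$, such a divisor has no zero in $\Delta_0$ unless $q$ divides $k$. In that case it has only a simple zero at $\omega_0$. All these divisors have modulus $\ge ct^\tau$ for $t^\tau/4\le|\omega-\omega_0|\le t^\tau/2$. Put
$$\langle f\rangle(\theta)=\frac1q\sum_{j=0}^{q-1}f(\theta+j/q,\omega_0).$$
This function is independent of $\omega$, and contains exactly the resonant modes of $f$ at $\omega_0$. If $f=\Pi f$ is holomorphic in $\Delta_0$ and $\langle f\rangle=0$, then $\nabla^{-1}f$ and $(\nabla^*)^{-1}f$ are holomorphic there. By the maximum principle, their norms are $\preceq\sup_{\Delta_0}\|f\|_r$, for any $r$.

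We define successively
$$\psi=(\nabla^*)^{-1}(\Pi g-g_0),\qquad\zeta=(\mu(\psi)-\psi)/a,\qquad w=\nabla^{-1}(\Pi\zeta-\zeta_0)+{\rm const}. \tag{3.2}$$
Here $g_0=\Pi\langle g\rangle$ and $\zeta_0=\Pi\langle\zeta\rangle$ in the resonant case, and $g_0=\zeta_0=0$ otherwise. The constant is fixed by $[U'w]=0$.

These functions are holomorphic in $\Delta_0$ or $\Delta(t')$, according to the case, and are real for real $\omega$. We have $[g]=[\zeta]=0$, and
$$\|\psi\|_{t/2}+\|\zeta\|_{t/2}+\|w\|_{t/2}\preceq\epsilon,$$
$$g+\mathcal Lw=g_0+(1-\Pi)g-\nabla^*\big(a(\zeta_0+(1-\Pi)\zeta)\big). \tag{3.3}$$
The terms $g_0$ and $\zeta_0$ are the obstructions to improving $U$. They turn out to be controlled by the action of the complex curves.

**Lemma 3.1.** *Let $t$ be resonant. Suppose that $A(\widetilde U)=F$ on $\Sigma(t)$, where $F$ is holomorphic in $\Delta(t)$, real on the real axis, and $|F|\le1$. Then*
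$$\|g_0\|_{L^2}+\|\zeta_0\|_{L^2}\preceq\epsilon^{7/5}.$$

**Proof.** Let $\psi_*=(\nabla^*)^{-1}\Pi g$. It is meromorphic in $\Delta_0$, with at most a simple pole at $\omega_0$. Its residue $\Psi$ is real and satisfies $[\Psi]=0$ and $\Psi'=-g_0$. The function
$$Z(\omega)=(\omega-\omega_0)^2\big(F(\omega)-A(U)+\tfrac12V(\psi_*)\big)$$
is holomorphic in $\Delta_0$ and real on the real axis. At $\omega_0$ we have $0<a\le1$, so
$$Z(\omega_0)=\tfrac12V(\Psi)\ge\tfrac12\|\Psi\|_{L^2}^2. \tag{3.4}$$

On $\partial\Delta_0$ we have $|Z|\le1$. On the part where ${\rm Im}\,\omega\ge t^\tau/100$, (2.7) and (3.1) give $Z\preceq\epsilon^3$. By symmetry the same bound holds where ${\rm Im}\,\omega\le-t^\tau/100$. These two arcs make up more than $49/50$ of the circle.

Since $\log|Z|$ is subharmonic, $Z(\omega_0)\preceq\epsilon^{3\cdot49/50}\le\epsilon^{14/5}$. By (3.4),
$$\|g_0\|_{L^2}\le2\pi K\|\Psi\|_{L^2}\preceq\epsilon^{7/5}.$$

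To estimate $\zeta_0$, put $b=\partial_\omega U/U'$ and $J=a(1+\nabla b)$. We differentiate $g$ with respect to $\omega$. By (2.2), the variation of $U$ contributes $(bg)'+\mathcal Lb$. The variation of the shifts contributes $a^--a$. Thus
$$\partial_\omega g=(bg)'+\nabla^*J. \tag{3.5}$$
For $|\omega-\omega_0|\le t^\tau/4$, Cauchy's inequalities give $\|b\|_t+\|J\|_{t/2}\preceq1$ and $\|\nabla^*J\|_{t/2}\preceq\epsilon$. It follows that $\|\Pi J\|_{t/2}\preceq\epsilon$ on the boundary of this disc, and hence at its center.

Using also (3.1), we find at $\omega_0$ that $\|J-[J]\|_0\preceq\epsilon$. After division by $a$,
$$\big\|\,[J]/a-1-\nabla b\,\big\|_0\preceq\epsilon. \tag{3.6}$$
Taking the mean shows that $[J]\,[1/a]$ is close to $1$, so $1/[J]\preceq1$.

Write $\approx$ for equality at $\omega=\omega_0$ and real $\theta$, up to an error $\preceq\epsilon^{7/5}$. From $\nabla^*\psi=g-g_0-(1-\Pi)g$, (3.1) and the bound on $g_0$, we get $\nabla^*\psi\approx g$. Differentiating the same identity in $\omega$, we get
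$$\nabla^*\partial_\omega\psi-(\psi')^-\approx\partial_\omega g.$$
At $\omega_0$, the average $\langle\cdot\rangle$ is invariant under the shifts. It therefore annihilates the ranges of $\nabla$ and $\nabla^*$. With (3.5), this gives $-\langle\psi\rangle'\approx\langle bg\rangle'$, that is, $\langle\psi+bg\rangle\approx{\rm const}$. By (3.6),
$$[J]\langle\zeta\rangle\approx\langle(\mu(\psi)-\psi)(1+\nabla b)\rangle=\mu(\psi)-\langle\psi\rangle-\langle b\nabla^*\psi\rangle\approx\mu(\psi)-\langle\psi+bg\rangle\approx{\rm const}.$$
Since $\langle\zeta\rangle$ has mean zero, $\langle\zeta\rangle\approx0$. ∎

Suppose now that $t$ is not resonant, or that Lemma 3.1 applies. Put $U^{\rm new}=U+U'w$ on $\Delta(t')$. By (3.1) and (3.3), $\|g+\mathcal Lw\|_{t'}\preceq\epsilon^{7/5}$. The other terms in (2.2) are $\preceq\epsilon^2$. By the choice of $M$,
$$\|E(U^{\rm new})\|_{t'}\le\epsilon^{6/5}=(t')^M,\qquad\|U^{\rm new}-U\|_{t'}+\|(U^{\rm new}-U)'\|_{t'}\le\epsilon^{4/5}. \tag{3.7}$$
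So $U^{\rm new}$ is a $t'$-approximation, provided that it is still admissible.

The convex sets $\Sigma(t)$ and $\Sigma(t')$ overlap. On their intersection, (2.6) and (3.7) give
$$\|\widetilde U-U^{\rm new}\|_{t'}\le2\epsilon^{4/5}\le t^{8\tau}\le\eta^4.$$
By the uniqueness in Proposition 2.1, *$U$ and $U^{\rm new}$ have the same exact solution there*.

We start the iteration with
$$t_0=e^{-c_2/\omega_*},\qquad U^{(0)}=U_{N(\omega_*)},$$
and put $t_{n+1}=t_n^{6/5}$. Take $c_2>0$ small, and then $\omega_*$ small. By (1.8), $U^{(0)}$ is a $t_0$-approximation with $\|(U^{(0)})'-1\|_{t_0}\le\delta/2$. By (3.7), all later approximations remain admissible.

We also have $t_0^{2\tau}>e^{-c_1/(2\omega_*)}$. Hence $\mathcal R$ contains $\Sigma(t_0)$ and the vertical segment from $\omega_*+i\omega_*$ down to it. By uniqueness, $A(\widetilde U^{(0)})=B_+$ on $\Sigma(t_0)$. As long as the iteration runs, the functions $A(\widetilde U^{(n)})$ continue $B_+$ analytically through the successive sets $\Sigma(t_n)$.

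There are two cases in which the iteration never stops.

1) Let $\omega_*\in\mathcal D_\tau$. For $q\le t_n^{-11/10}$ we have
$$|\omega_*-p/q|\ge e^{-1/\sqrt{\omega_*}}\,t_n^{11\tau/10}\ge2t_n^{6\tau/5},$$
because $t_n\le e^{-c_2/\omega_*}$. So no $t_n$ is resonant.

2) Let $\widehat B$ converge, with sum $F$, and let $\omega_*$ be any sufficiently small positive number. By Theorem 2.2, $B_+=F$ on $\Sigma(t_0)$. By induction and analytic continuation, $A(\widetilde U^{(n)})=F$ on $\Sigma(t_n)$. So Lemma 3.1 applies at every resonant step.

In both cases, (3.7) shows that $U^{(n)}(\cdot,\omega_*)$ converges in $C^1$ to a real solution $U_*$ of $E(U_*)=0$. By Lemma 1.1, $A(U_*)=B(\omega_*)$.

Let $\omega=\omega_*+i\eta\in\Sigma(t_n)$ and $k\le n$. By (2.6) and (3.7), the $C^1$ distance on the real axis from $\widetilde U^{(n)}(\cdot,\omega)$ to $U^{(k)}(\cdot,\omega)$ is $O(t_k)$. Each $U^{(k)}$ is continuous in $\omega$ at $\omega_*$. Letting first $\eta\to0$ and then $k\to\infty$, we see that the exact solutions tend to $U_*$ in $C^1$.

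Their derivatives are bounded for $|{\rm Im}\,\theta|\le\eta$, so their shifts converge uniformly as well. We can therefore pass to the limit in $A$ and $I$. With (2.8), we obtain:

**Proposition 3.2.** *Let $\omega_*>0$ be small enough, depending on the domain and on $\tau$. Assume that $\omega_*\in\mathcal D_\tau$ or that $\widehat B$ converges. Then $E(U)=0$ has, at $\omega=\omega_*$, a real $C^1$ solution $U_*$ with $|U_*'-1|\le\delta$. The function $B_+$ continues analytically along $\omega_*+i\eta$, $0<\eta\le\omega_*$, starting from $\omega_*+i\omega_*\in D_+$, and*
$$\lim_{\eta\to0}B_+(\omega_*+i\eta)=B(\omega_*),\qquad\lim_{\eta\to0}B_+'(\omega_*+i\eta)=I(U_*). \tag{3.8}$$

## 4. Isospectral domains and ellipses.

We use the following result of [MaMe, section 7], also recalled in [Vi, section 2.2]. Consider smooth tables of positive curvature for which $\ell$ is not a limit from below of lengths of periodic orbits with winding number $\ge2$. Two such tables with the same Dirichlet spectrum have the same $\ell$ and the same $\beta_j$.

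This non-coincidence condition is known to hold for analytic boundaries, for the following reason. A periodic orbit with $q$ reflections and length $\le\ell$ has a chord of length $\le\ell/q$. In Lazutkin's coordinates the angle variable $y$ changes by $O(y^4)$ at each reflection. So, after a choice of orientation, all the angles are $O(1/q)$. The length is then $p\ell-O(q^{-2})$, where $p$ is the winding number, and $p=1$ when $q$ is large.

For bounded $q$, the orbits of length $\ge\ell/2$ stay in a compact set of polygons with distinct consecutive vertices. The length is analytic near this set, so it has only finitely many critical values on it.

Now let two domains have the same $\ell$ and the same $\widehat B$. Since $\beta_3=\Lambda^3/24$, the same dilation normalizes both. By Theorem 2.2, their functions $B_+$ agree on a common disc $D_+$. Hence so do the continuations in Proposition 3.2, and the limits in (3.8).

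By Lemma 1.1, $I(U_*)$ is the slope of a supporting line of $B$ at $\omega_*$. When $\omega_*$ is irrational, it therefore equals $B'(\omega_*)$. This proves:

**Theorem 4.1.** *Let $\Omega$ and $\Omega'$ be domains with analytic boundaries of positive curvature, and let $\tau\ge3$. Assume that they have the same Dirichlet spectrum, or just the same Marvizi–Melrose invariants $\ell,\beta_3,\beta_5,\dots$. Then there is $\omega_2>0$ such that, for every $\omega\in\mathcal D_\tau\cap\,]0,\omega_2[$, both billiards have an invariant curve on which they are conjugate to the rotation by $\omega$, and*
$$\beta_\Omega(\omega)=\beta_{\Omega'}(\omega),\qquad\beta_\Omega'(\omega)=\beta_{\Omega'}'(\omega).$$

In particular, convex caustics of the two domains with such a rotation number have the same length and the same Lazutkin parameter. By (0.1), the hypothesis also holds whenever $L_q(\Omega)=L_q(\Omega')$ for infinitely many $q$.

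We turn to the case where $\widehat B$ converges, with sum $F$. For each small $\omega>0$, let $U_\omega$ be given by Proposition 3.2, and let $\chi_\omega$ be the circle map associated to it in the proof of Lemma 1.1. By (3.8), $B(\omega)=F(\omega)$ and $I(U_\omega)=F'(\omega)$.

In the phase space coordinates $x$ and $\xi=s'(x)(1-\cos\varphi)$, the corresponding invariant curve is the graph of
$$f_\omega(x)=-h_1(x,\chi_\omega(x))=h_2(\chi_\omega^{-1}(x),x).$$
These functions are uniformly Lipschitz, because $|U_\omega'-1|\le\delta$.

Invariant graphs with different rotation numbers are disjoint. Since the rotation number is monotone and $h_{12}<0$, we get $f_\omega<f_\nu$ for $\omega<\nu$. This remains true at $\omega=0$ if we put $f_0=0$. Moreover,
$$\int_0^1(f_\nu-f_\omega)\,dx=F'(\nu)-F'(\omega),\qquad0\le\omega<\nu.$$
So $\omega\mapsto f_\omega$ is continuous in $L^1$. By the Lipschitz bound it is also continuous in the uniform norm. We conclude:

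**Theorem 4.2.** *Suppose that the Marvizi–Melrose series of a domain has a positive radius of convergence. Then its sum equals $\beta(\omega)+\ell\omega$ for all small $\omega\ge0$. For some $\omega_2>0$, the map $(x,\omega)\mapsto(x,f_\omega(x))$ is a homeomorphism from $(\mathbf R/\mathbf Z)\times[0,\omega_2[$ onto a neighborhood of the glancing circle $\varphi=0$. Each circle $\omega={\rm const}$ is mapped to an invariant graph with rotation number $\omega$.*

For an ellipse the series does converge. Indeed, Joachimsthal's integral says that $\lambda=\kappa^{-1/3}\sin\varphi$ is conserved. For small $\lambda>0$, its level curve carries the invariant measure
$$\kappa^{2/3}(1-\lambda^2\kappa^{2/3})^{-1/2}ds.$$
The normalized primitive of this measure conjugates the billiard map to a rotation. The billiard map is analytic across $\varphi=0$, so the rotation number $\omega=2\lambda/\Lambda+O(\lambda^2)$ is analytic and invertible near $\lambda=0$. By Lemma 1.1,
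$$B'(\omega)=\int_0^\ell\Big(1-\sqrt{1-\lambda(\omega)^2\kappa^{2/3}}\Big)ds,$$
and this is analytic at $\omega=0$.

Also, $\ell$ and $\beta_3$ distinguish ellipses from one another, as observed in [Sor]. For the semi-axes $\alpha\ge1$ and $1/\alpha$, the perimeter increases with $\alpha$, while
$$\Lambda=2\pi/{\rm AGM}\big(\tfrac12(\alpha+\alpha^{-1}),1\big)$$
decreases strictly. Here AGM is the arithmetic–geometric mean. So the dilation invariant ratio $\Lambda^3/\ell$ determines the eccentricity.

Finally, the theorem of the preprints [OA1], [OA2] is the following. A smooth convex table of positive curvature is an ellipse if a full annulus adjacent to the glancing circle is continuously foliated by essential curves, each of which is invariant. Theorem 4.2 provides such a foliation.

**Corollary 4.3.** *Granting the theorem of [OA1], [OA2], the Marvizi–Melrose series of a domain with analytic boundary of positive curvature converges if and only if the domain is an ellipse. Such a domain is congruent to a given ellipse as soon as it has the same Marvizi–Melrose invariants.*

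Whether these invariants determine an arbitrary analytic domain is not decided here.
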